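\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{breaklinks=true}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\D}{\partial}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\hn}{\mathbb{N}}
\newcommand{\hr}{\mathbb{R}}

\begin{document}

\title[The CLP, Coxeter groups, and Kleiner's conjecture]{The Combinatorial Loewner Property, Coxeter groups, and Kleiner's conjecture}
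\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the boundary of a one-ended hyperbolic Coxeter group has the Combinatorial Loewner Property if its conformal dimension exceeds $1$ and exceeds that of every proper connected parabolic limit set. When all labels are finite, this condition is also necessary. We then give groups which satisfy the condition and whose boundaries do not attain their conformal dimension. This disproves Kleiner's conjecture for boundaries of hyperbolic groups.
\end{abstract}

\maketitle
\tableofcontents

\setlength{\parskip}{\smallskipamount}

\section{Introduction}

\subsection{Overview}

Quasiconformal analysis can be carried out on the boundary $\D\Ga$ of a hyperbolic group when $\D\Ga$ is quasi-Moebius homeomorphic to a Loewner space\footnote{By a \emph{Loewner space} we mean a compact Ahlfors $p$-regular, $p$-Loewner metric space with $p>1$, see \cite{HeK}.}. Few such groups are known; the standard examples come from rank one symmetric spaces and Fuchsian buildings \cite{HeK,BP}. Kleiner \cite{K} introduced a discrete and quasi-Moebius invariant substitute, the \emph{Combinatorial Loewner Property} (CLP). He conjectured that a self-similar space with the CLP, and in particular a group boundary with the CLP, is quasi-Moebius homeomorphic to a Loewner space \cite[Conjecture 7.5]{K}.

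Bourdon and Kleiner \cite{BK1} established the CLP for several families of Coxeter groups, and Clais \cite{Cl} did so for some right-angled buildings. Groups without the CLP are constructed in \cite{BK2}. Anttila and Eriksson-Bique \cite{AE1} disproved the conjecture for self-similar spaces, and further counterexamples appear in \cite{AER,AE2}. These papers leave open the case of group boundaries, which motivated the conjecture.

This paper has two aims. The first is to remove the combinatorial hypothesis from the CLP criterion of \cite{BK1}, leaving only a comparison of conformal dimensions. The second is to decide whether the resulting criterion produces Loewner spaces. It does not, and Kleiner's conjecture fails for hyperbolic groups.

\subsection{Statement of results}

Let $(\Ga,S)$ be a hyperbolic Coxeter group with connected boundary. For $s\ne t$ in $S$, the \emph{label} $m_{st}$ is the order of $st$. A \emph{special subgroup} $\Ga_I$ is generated by a subset $I\subset S$, its conjugates are the \emph{parabolic subgroups}, and their non-empty limit sets are the \emph{parabolic limit sets}. We write $\Confdim$ for the Ahlfors regular conformal dimension, and consider the condition
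\begin{equation}\tag{D}\label{D}
\begin{gathered}
\Confdim(\D\Ga)>1,\ \text{ and }\ \Confdim(Y)<\Confdim(\D\Ga)\\
\text{for every connected parabolic limit set } Y\ne\D\Ga .
\end{gathered}
\end{equation}

\subsection*{A criterion for the CLP}

\begin{theorem}[Theorem \ref{suff}]\label{introsuff}
If $\Ga$ satisfies \eqref{D}, then $\D\Ga$ has the CLP.
\end{theorem}

Theorem 1.1 of \cite{BK1} requires in addition that any two distinct proper connected parabolic limit sets have totally disconnected or empty intersection. Without that requirement the criterion can be applied to a minimal subgroup of full dimension, and so it says something about every Coxeter group.

\begin{corollary}[Corollary \ref{special}]
If $\Confdim(\D\Ga)>1$, then $\Ga$ has a special subgroup whose boundary has the CLP and has the same conformal dimension as $\D\Ga$.
\end{corollary}

Bourdon and Kleiner ask, at the end of \cite[Section 9]{BK1}, whether the CLP holds for the groups of Benoist \cite{Ben}. These are virtually fundamental groups of closed $4$-manifolds, they are not quasi-isometric to $\hh^4$, and their Davis chamber is a product of two triangles. The answer is positive.

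\begin{corollary}[Proposition \ref{product}]
If the Davis chamber of $\Ga$ is a product of two simplices of dimension at least $2$, then $\D\Ga$ has the CLP.
\end{corollary}

For a large class of groups the criterion is a characterization.

\begin{theorem}[Theorem \ref{nec}]\label{intronec}
Suppose that all labels $m_{st}$ are finite. Then $\D\Ga$ has the CLP if and only if $\Ga$ satisfies \eqref{D}.
\end{theorem}

We do not know whether \eqref{D} is necessary when infinite labels are allowed.

\subsection*{Kleiner's conjecture}
If $\D\Ga$ is quasi-Moebius homeomorphic to a Loewner space, then it attains its conformal dimension, and \eqref{D} follows from the porosity of proper limit sets \cite[Propositions 8.3 and 8.4]{CM}. So Theorem \ref{introsuff} covers every Coxeter group which could have a Loewner boundary, and Kleiner's conjecture would imply that \eqref{D} characterizes these groups.

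For $n\ge 6$, let $L_n$ be the graph whose vertices are the subsets of $\{1,\dots,n\}$ with two or three elements, each pair being joined to the triples which contain it. For $q\geq 4$ even, let $\Ga_{n,q}$ be the Coxeter group with one generator for each vertex of $L_n$, with label $q$ for adjacent vertices and $\infty$ for the others.

\begin{theorem}[Theorem \ref{counter}]\label{introcounter}
The group $\Ga_{n,q}$ is hyperbolic and satisfies \eqref{D}. Its boundary has the CLP and does not attain its Ahlfors regular conformal dimension. In particular $\D\Ga_{n,q}$ is not quasi-Moebius homeomorphic to a Loewner space.
\end{theorem}

These groups are among the highly symmetric Coxeter groups of \cite[Section 9.3]{BK1}, so their CLP is due to Bourdon and Kleiner. What is new is condition \eqref{D} and the failure of attainment.

\subsection{Discussion of the proofs}

\subsection*{The criterion}
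A curve is either generic or lies within $2^{-n}$ of a proper parabolic limit set $Y$. Under \eqref{D}, curves in $Y$ have small modulus on scale $2^{-n}$ when $n$ is large. We refine this estimate below that scale with the modulus of \emph{all} curves, so there is no need to know which limit sets a curve follows at finer scales. The result is a recursion with a small coefficient (Proposition \ref{recursion}). It replaces \cite[Corollary 6.4]{BK1}, where the intersection hypothesis is used. The rest of the argument follows the proof of \cite[Theorem 8.6]{BK1}.

\subsection*{The converse}
Under the CLP, the masses of admissible functions subconverge to a finite measure which yields admissible functions on all scales. It plays the role of an energy measure, as in \cite{MS}. If a limit set does not separate the boundary, its curves can be pushed off it, into a region of arbitrarily small measure. This forces its conformal dimension to drop.

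\subsection*{The counterexample}
A large compact group $K$ acts on $\D\Ga_{n,q}$ by isometries. At every location and scale we find an open set whose frontier lies in one $K$-orbit. A $K$-invariant function can be made constant on all these sets, and what remains of the boundary is porous. If the conformal dimension were attained, this would give a non-constant function of zero energy, contrary to the CLP. The open sets are a group-theoretic counterpart of the removable edges of \cite{AE1}, and the idea of using such sets comes from that paper.

\subsection{Organization of the paper}
Section \ref{prelim} collects the results that we quote. Section \ref{secsuff} proves Theorem \ref{introsuff}, and Section \ref{secnec} proves Theorem \ref{intronec}. Section \ref{secatt} gives an obstruction to attainment. Section \ref{secex} treats the examples. For the failure of Kleiner's conjecture alone, Section \ref{secatt} and Subsections \ref{symmetric} and \ref{nonatt} suffice.

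\subsection*{Notation and conventions}
Curves are continuous and are identified with their images, so a connected finite union of curves is a curve. Balls are open, $\lambda B$ has the same center as $B$ and $\lambda$ times its radius, and $N_r(E)$ is the open $r$-neighborhood of $E$. We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if also $g\lesssim f$. Statements in \cite{BK1} are numbered as in the arXiv version.

\section{Combinatorial modulus and Coxeter groups}\label{prelim}

This section fixes notation and states the known results used below.

\subsection{Combinatorial modulus}

Let $Z$ be a compact doubling metric space. For $k\in\hn$, let $G_k$ be the cover of $Z$ by the balls of radius $2^{-k}$ centered on a maximal $2^{-k}$-separated set. For $\rho:G_k\to\hr_+$ and a curve $\ga$, put $L_\rho(\ga)=\sum_{B\cap\ga\ne\emptyset}\rho(B)$. The function $\rho$ is \emph{admissible} for a curve family $\F$ if $L_\rho\ge1$ on $\F$. The \emph{modulus} $\Mod_p(\F,G_k)$ is the infimum of the \emph{mass} $\|\rho\|_p^p$ over admissible functions. We always take admissible functions to vanish on the balls which meet no curve of $\F$. For $Y\subset Z$, we denote by $\F_t(Y)$ the family of curves in $Y$ of diameter at least $t$.

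Modulus is monotone and subadditive in $\F$, and continuous in $p$. It changes by a bounded factor if $G_k$ is replaced by a comparable cover of $Z$, or of a closed subset containing the curves \cite[Section 2.1]{BK1}. Suppose that $n\le k$ and that, for each $B\in G_n$, the function $\psi_B:G_k\to\hr_+$ is supported on balls meeting $\lambda B$. Then the doubling property gives
\begin{equation}\label{overlap}
\Big\|\sum_{B}c_B\psi_B\Big\|_p^p\le C\sum_B c_B^p\,\|\psi_B\|_p^p\qquad(c_B\ge0),
\end{equation}
where $C$ depends only on $\lambda$, $p$ and $Z$.

For continua $E_1,E_2$, let $\F(E_1,E_2)$ be the family of curves joining them, and let $\Delta=\dist(E_1,E_2)/\min_i\diam E_i$. An arcwise connected space $Z$ has the \emph{CLP with exponent $p>1$} if there are positive increasing functions $\phi,\psi$, with $\lim_{t\to0}\psi(t)=0$, such that
$$\phi(\Delta^{-1})\le\Mod_p(\F(E_1,E_2),G_k)\le\psi(\Delta^{-1})$$
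for all disjoint non-degenerate continua and all $k$ with $2^{-k}\le\min_i\diam E_i$. A space quasi-Moebius homeomorphic to a $p$-Loewner space has the CLP with exponent $p$ \cite[Theorem 2.6]{BK1}.

\begin{lemma}[{\cite[Lemmas 2.7 and 2.8]{BK1}}]\label{join}
Suppose $Z$ has the CLP with exponent $Q$, and let $\delta>0$. There are $\Lambda,C\geq1$ with the following property. Let $E_1,E_2$ be continua of diameter at least $\delta r$ in a ball $B$ of radius $r$, let $2^{-k}\le\delta r$, and let $\rho:G_k\to\hr_+$. Then some curve $\eta\subset\Lambda B$ joining $E_1$ to $E_2$ satisfies
$$L_\rho(\eta)\le C\Big(\sum_{B'\cap\Lambda B\ne\emptyset}\rho(B')^Q\Big)^{1/Q}.$$
\end{lemma}

\subsection{Boundaries of Coxeter groups}

From now on $(\Ga,S)$ is a hyperbolic Coxeter group with connected boundary $Z$, and $Q=\Confdim(Z)$. Let $X$ be the Cayley graph, $e$ the identity, $|g|$ the word length, and $(\cdot|\cdot)$ the Gromov product based at $e$. We equip $Z$ with a visual metric $d(x,y)\asymp a^{-(x|y)}$, obtained by the usual chain construction \cite{GH}. Every automorphism of $X$ fixing $e$ is then an isometry of $Z$. The group $\Ga$ acts by bi-Lipschitz maps.

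For $s\in S$, the \emph{wall} $W_s$ is the set of edges preserved by $s$. It separates $X$ into two convex half-spaces $H_-(s)\ni e$ and $H_+(s)\ni s$, exchanged by $s$. Their limit sets cover $Z$ and intersect in $\D W_s$, which is the fixed point set of $s$. A geodesic crosses each translate of a wall at most once. Special subgroups are convex in $X$, so $d$ restricts to a visual metric on $\D\Ga_I$. Proper parabolic limit sets are nowhere dense, and only finitely many have diameter larger than a given positive number. See \cite{D} and \cite[Section 5.1]{BK1}.

\begin{theorem}[{\cite[Proposition 3.3 and Corollary 3.7]{BK1}, \cite{Car}}]\label{critical}
Let $Y$ be a connected parabolic limit set, possibly $Z$.
\begin{enumerate}
\item $Y$ is \emph{linearly connected}: any $x,y\in Y$ lie on a curve in $Y$ of diameter $\lesssim d(x,y)$.
\item $Y$ is \emph{approximately self-similar}: its balls, rescaled to radius $1$, are uniformly bi-Lipschitz to open subsets of $Y$.
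\item For small $t>0$, the sequence $\Mod_p(\F_t(Y),G_k)$ tends to $0$ if $p>\Confdim(Y)$, and is bounded away from $0$ if $1\le p\le\Confdim(Y)$.
\item If $Y$ has the CLP, then the exponent is $\Confdim(Y)$.
\end{enumerate}
\end{theorem}

The identification of the critical exponent in (3) is due to Carrasco Piaggio and, independently, to Keith and Kleiner. We fix a small $d_0>0$ and put $M_k(p)=\Mod_p(\F_{d_0}(Z),G_k)$ and $M_k=M_k(Q)$. The next estimate is the rescaling step of \cite[Proposition 3.6]{BK1}.

\begin{lemma}\label{rescale}
Let $\lambda\ge1$ and $\delta>0$. There is $C$ such that for all $n\le k$ and all $B\in G_n$,
$$\Mod_Q\big(\F_{\delta2^{-n}}(\lambda B),G_k\big)\le C\,M_{k-n}.$$
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Cover $\lambda B$ by boundedly many balls $B'$ of radius $r=\delta2^{-n}/8$. Each curve of the family has a subcurve of diameter at least $r/2$ in one of the balls $2B'$. Rescale $2B'$ by Theorem \ref{critical}(2). As $d_0$ is small, these subcurves are sent into $\F_{d_0}(Z)$, and $G_k$ is sent to a cover comparable to $G_{k-n}$. Now pull back an admissible function.
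\end{proof}

Given $r>0$, a curve in $\F_{d_0}(Z)$ is \emph{$r$-generic} if it lies in $N_r(Y)$ for no connected parabolic limit set $Y\ne Z$. Let $m_k(p)$ be the $p$-modulus on $G_k$ of the $r$-generic curves, and let $m_k=m_k(Q)$.

\begin{theorem}[{\cite[Section 8]{BK1}}]\label{generic}
Let $r$ be small enough. Then $m_k(p)>0$, and the following hold.
\begin{enumerate}
\item There are $C_0\ge1$ and $b\in(0,1)$ such that, for all $p\in[Q,Q+1]$, the numbers $\ell_k=m_k(p)^{-1/p}$ satisfy
$$\ell_{k+n}\le C_0\,\ell_k\sum_{j=0}^n b^j\ell_{n-j}\qquad(k,n\in\hn).$$
\item If $Q>1$, $\inf_k m_k>0$ and $\sup_k M_k<\infty$, then $Z$ has the CLP.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Proposition 8.3]{BK1}. Part (2) combines Lemma 8.1 and Propositions 2.9 and 3.4 of that paper. Neither uses any hypothesis on parabolic subgroups.

\section{A sufficient condition for the CLP}\label{secsuff}

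In this section we prove Theorem \ref{introsuff}. The first step compares the modulus of all curves with that of generic curves.

\subsection{A recursion for the modulus}

\begin{proposition}\label{recursion}
Assume \eqref{D}. For every large enough $n$, taking $r=2^{-n}$ in the definition of $m_k$, one has
$$M_k\le m_k+\tfrac12M_{k-n}\qquad\text{for all } k\ge n.$$
\end{proposition}

\begin{proof}
Let $\mathcal Y$ be the finite set of proper connected parabolic limit sets of diameter at least $d_0/2$. When $r\le d_0/4$, a curve of $\F_{d_0}(Z)$ which is not $r$-generic belongs to $\F_{d_0}(N_r(Y))$ for some $Y\in\mathcal Y$. Fix such a $Y$. By \eqref{D} and Theorem \ref{critical}(3), there are functions $\sigma_n:G_n\to\hr_+$, admissible for $\F_{d_0/2}(Y)$, with $\|\sigma_n\|_Q\to0$.

Let $\ga\in\F_{d_0}(N_r(Y))$. Choose a chain of points on $\ga$ with steps less than $r$, whose ends are at distance at least $d_0$. Move each point to a nearest point of $Y$, and join consecutive ones using the linear connectivity of $Y$. This gives $\ga'\in\F_{d_0/2}(Y)$ such that $\ga$ meets $\lambda B$ whenever $B\in G_n$ meets $\ga'$. Here $\lambda\ge2$ depends only on $Y$. For $n$ large, $\ga$ is not contained in $2\lambda B$, so it has a subcurve in $\F_r(2\lambda B)$.

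By Lemma \ref{rescale}, the family $\F_r(2\lambda B)$ has an admissible function $\psi_B$ on $G_k$ of mass $\lesssim M_{k-n}$. Let $\rho=\sum_{B\in G_n}\sigma_n(B)\psi_B$. Then
$$L_\rho(\ga)\ge\sum_{B\cap\ga'\ne\emptyset}\sigma_n(B)\,L_{\psi_B}(\ga)\ge L_{\sigma_n}(\ga')\ge1 .$$
By \eqref{overlap},
$$\Mod_Q\big(\F_{d_0}(N_r(Y)),G_k\big)\le C\,\|\sigma_n\|_Q^Q\,M_{k-n},$$
with $C$ independent of $n$ and $k$. Sum over $\mathcal Y$ and take $n$ large.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{suff}
If $\Ga$ satisfies \eqref{D}, then $Z$ has the CLP.
\end{theorem}

\begin{proof}
Fix $r$ so small that both Proposition \ref{recursion} and Theorem \ref{generic} apply. Iterating the proposition, and using that the $m_k$ are positive, we find $\theta\in(0,1)$ such that
\begin{equation}\label{convolution}
M_k\lesssim\sum_{j=0}^k\theta^j m_{k-j}.
\end{equation}
From here on we follow the scheme of \cite[Section 8.2]{BK1}.

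For $p\in[Q,Q+1]$ put $u_k=\sum_{j=0}^kb^j\ell_{k-j}\geq \ell_k$. Then $\ell_{k+n}\le C_0\ell_ku_n$ and
$$u_{k+n}=\sum_{j=0}^{n-1}b^j\ell_{k+n-j}+b^nu_k .$$
Bounding $\ell_{k+n-j}$ by $C_0\ell_{n-j}u_k$, or by $C_0\ell_ku_{n-j}$, gives
\begin{align}
u_{k+n}&\le A\,u_ku_n,\label{sub}\\
u_{k+n}&\le C_0\,\ell_k\sum_{j=0}^{n-1}b^ju_{n-j}+b^nu_k,\label{tail}
\end{align}
where $A=\max\{C_0,\#G_0\}\ge 1/\ell_0$ does not depend on $p$.

\emph{First step: for $p=Q$, one has $Au_n\ge1$ for all $n\ge1$.} Otherwise, by continuity, $Au_n<1$ for some $n\geq 1$ and some $p>Q$. For this $p$, inequality \eqref{sub} gives $u_{jn}\to0$ as $j\to\infty$, so $m_{jn}(p)\to\infty$. This is impossible, since $m_k(p)\le M_k(p)\to0$. From now on $p=Q$.

\emph{Second step: $u_k^{1/k}\to1$.} By \eqref{sub} and the first step, $u_k^{1/k}$ has a finite limit $\alpha\ge1$. If $\alpha>1$, then \eqref{tail} with $n=k$ reads
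$$\alpha^{2k+o(k)}\le\ell_k\,\alpha^{k+o(k)}+\alpha^{k+o(k)}.$$
Thus $m_k\to0$, and $M_k\to0$ by \eqref{convolution}. This contradicts Theorem \ref{critical}(3).

\emph{Last step.} We have $m_{k-j}\le(C_0u_j)^Qm_k$, and $\sum_j\theta^ju_j^Q<\infty$ by the second step. So \eqref{convolution} gives $M_k\lesssim m_k$, and therefore $\inf m_k>0$. Hence the sequences $\ell_k$ and $u_k$ are bounded. Letting $n\to\infty$ in \eqref{tail} and using the first step, we get
$$A^{-1}\le C_0(1-b)^{-1}\big(\sup\nolimits_j u_j\big)\,\ell_k .$$
So $m_k$ is bounded, and $M_k$ is too. Theorem \ref{generic}(2) concludes the proof.
\end{proof}

\begin{corollary}\label{special}
If $Q>1$, there is $I\subset S$ such that $\D\Ga_I$ has the CLP and $\Confdim(\D\Ga_I)=Q$.
\end{corollary}

\begin{proof}
Take $I$ minimal such that $\D\Ga_I$ is connected and has conformal dimension $Q$. A proper connected parabolic limit set of $\Ga_I$ is bi-Lipschitz to $\D\Ga_J$ for some $J\subsetneq I$. Its conformal dimension is at most $Q$ by Theorem \ref{critical}(3), and differs from $Q$ by minimality. So $\Ga_I$ satisfies \eqref{D}.
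\end{proof}

\section{Limit sets in a combinatorially Loewner boundary}\label{secnec}

In this section $Z$ is assumed to have the CLP. We give two conditions under which a limit set has conformal dimension less than $Q$. The first leads to Theorem \ref{intronec}, and the second is used in Section \ref{secex}.

\subsection{Controlling measures}

Cover $Z$ by finitely many non-degenerate continua of diameter less than $t/3$. Every curve in $\F_t(Z)$ joins two disjoint ones, so
\begin{equation}\label{bounded}
\sup_k\Mod_Q(\F_t(Z),G_k)<\infty\qquad\text{for every }t>0.
\end{equation}

\begin{definition}
A finite Borel measure $\nu$ on $Z$ \emph{controls} $\F_t(Z)$ if there is $\Lambda\ge1$ such that, for all large $j$, the function $B\mapsto\nu(\Lambda B)^{1/Q}$ on $G_j$ is admissible for $\F_t(Z)$.
\end{definition}

\begin{lemma}\label{measure}
For every $t>0$ there is a measure which controls $\F_t(Z)$. If a compact group $K$ acts continuously on $Z$ by isometries, the measure can be chosen $K$-invariant.
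\end{lemma}

\begin{proof}
By \eqref{bounded} there are functions $\rho_k$ on $G_k$, admissible for $\F_{t/2}(Z)$, of bounded mass. Let $\nu_k$ be the measure with weight $\rho_k(B)^Q$ at the center of each $B\in G_k$. A subsequence converges weakly to a finite measure $\nu$.

Fix $j$ large and let $k\gg j$. The constants below do not depend on $j$ or $k$. For $B\in G_j$, both $B$ and $5B\setminus3B$ contain a curve of diameter at least $2^{-j-1}$. Joining these by Lemma \ref{join}, we get a curve $\eta_B\subset\Lambda B$ of diameter at least $2^{-j}$ with $L_{\rho_k}(\eta_B)\le C\nu_k(\Lambda B)^{1/Q}$. If $B'\in G_j$ meets $B$, the same lemma joins $\eta_B$ to $\eta_{B'}$ by a curve in $\Lambda B$ which obeys the same bound, after increasing $\Lambda$ and $C$.

Given $\ga\in\F_t(Z)$, choose distinct balls $B_1,\dots,B_N\in G_j$ meeting $\ga$, such that consecutive ones intersect and $\diam(B_1\cup B_N)\geq t$. The curves $\eta_{B_i}$ and the curves joining consecutive ones form a curve of diameter at least $t/2$. Hence $1\le2C\sum_i\nu_k(\Lambda B_i)^{1/Q}$. In the limit, $1\le2C\sum_i\nu(2\Lambda B_i)^{1/Q}$. So a multiple of $\nu$ controls $\F_t(Z)$.

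Now suppose $\nu$ controls $\F_t(Z)$ with constant $\Lambda$, and let $\kappa\in K$. A ball of $G_j$ meeting $\kappa\ga$ meets $\kappa B$ for some $B\in G_j$ meeting $\ga$, and each $B$ arises boundedly many times. Therefore
$$1\lesssim\sum_{B\cap\ga\ne\emptyset}\nu\big(\kappa((\Lambda+2)B)\big)^{1/Q}.$$
Integrate over $K$ and use the concavity of $x\mapsto x^{1/Q}$. A multiple of the average of $\nu$ over $K$ controls $\F_t(Z)$.
\end{proof}

\subsection{Non-separating limit sets}

\begin{proposition}\label{nonsep}
Let $Y=\D\Ga_I$ be connected, and suppose that $Z\setminus Y$ is non-empty and connected. Then $\Confdim(Y)<Q$.
\end{proposition}

\begin{proof}
We first push curves off $Y$. For $n\in\hn$ and $y\in Y$, let $h_y$ be the $n$-th vertex of a geodesic ray from $e$ to $y$ in $\Ga_I$. By hyperbolicity there is $R$, independent of $n$, such that $|h_y^{-1}h_{y'}|\le R$ whenever $d(y,y')\le a^{-n}$. Fix $z_0\notin Y$. The open set $Z\setminus Y$ is $\Ga_I$-invariant and path connected, so it contains a curve $\omega$ through all points $hz_0$ with $h\in\Ga_I$ and $|h|\le R$. Then $h_y\omega$ meets $h_{y'}\omega$ whenever $d(y,y')\le a^{-n}$.

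Since $\omega$ is compact and disjoint from $Y$, the products $(z|x)$ with $z\in\omega$ and $x\in\Ga_I\cup Y$ are bounded. So for $z\in\omega$ and $x\in Y$,
$$(h_yz|h_yx)\le n+O(1),\qquad (h_yz|h_y)=n-(z|h_y^{-1})+O(1)\ge n-O(1).$$
As $h_yY=Y$, there is $c\ge1$, independent of $n$ and $y$, with
$$h_y\omega\subset B(y,ca^{-n})\setminus N_{a^{-n}/c}(Y).$$
Let $t$ be small and $\ga\in\F_{2t}(Y)$. Taking the union of the $h_y\omega$ along a fine chain of points of $\ga$, we obtain for $n$ large a curve $\ga'\in\F_t(Z)$ contained in $N_{ca^{-n}}(\ga)\setminus N_{a^{-n}/c}(Y)$.

Let $\nu$ control $\F_t(Z)$ with constant $\Lambda$. Given $j$ large, let $n$ be the largest integer with $a^{-n}/c\ge(\Lambda+1)2^{-j}$. If $B'\in G_j$ meets $\ga'$, then $\Lambda B'\subset\lambda B\setminus Y$ for some $B\in G_j$ meeting $\ga$, where $\lambda$ is independent of $j$ and $\ga$. Each $B$ arises boundedly many times. So a fixed multiple of $B\mapsto\nu(\lambda B\setminus Y)^{1/Q}$, restricted to the balls meeting $Y$, is admissible for $\F_{2t}(Y)$. Its mass is
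$$\lesssim\nu\big(N_{(\lambda+1)2^{-j}}(Y)\setminus Y\big),$$
which tends to $0$. Apply Theorem \ref{critical}(3).
\end{proof}

\begin{lemma}\label{connected}
If all labels are finite and $Y=\D\Ga_I\neq Z$, then $Z\setminus Y$ is connected.
\end{lemma}

\begin{proof}
We argue by induction on $|I|$. There is nothing to prove if $Y$ is empty. Otherwise $Y$ has at least two points. Let $I'=\{s\in S~;~sY=Y\}\supset I$. Since $\Ga_{I'}$ preserves $Y$, its limit set is $Y$, and so $I'\ne S$.

Let $s\notin I'$. We claim that $U_s=\D H_+(s)\setminus Y$ is connected. One has $\Ga_I\cap s\Ga_Is=\Ga_J$ with $J=I\cap sIs$ \cite[Lemma 5.3.6]{D}, and $\D\Ga_J=Y\cap sY$ because these subgroups are quasiconvex \cite[p.~164]{G}. As $sY\ne Y$ and $s^2=e$, we have $Y\not\subset sY$, so $J\ne I$. By induction $Z\setminus(Y\cap sY)$ is connected, and it is dense. Let $F=Y\cap\D W_s$. Then $F\subset Y\cap sY$, so $Z\setminus F$ is connected. Also $F=Y\cap\D H_+(s)$, because $\Ga_I\subset H_-(s)$. The folding map $Z\to\D H_+(s)$, equal to the identity on $\D H_+(s)$ and to $s$ on $\D H_-(s)$, is continuous and sends $Z\setminus F$ onto $U_s$. The claim follows.

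A geodesic ray from $e$ to a point outside $Y$ leaves $\Ga_{I'}$ along an edge $(g,gs)$ with $s\notin I'$, and then remains in $gH_+(s)$. Hence
$$Z\setminus Y=\bigcup\{gU_s~;~g\in\Ga_{I'},\ s\notin I'\}.$$
It is now enough to show that $U_s$ meets $U_t$ for $t\notin I'$, and meets $tU_s$ for $t\in I'$. Let $t\ne s$. The sector $\Sigma=H_-(s)\cap H_-(t)$ has finitely many translates under the finite group $\langle s,t\rangle$, and their limit sets cover $Z$. So $\D\Sigma$ has non-empty interior. If $w_0$ is the longest element of $\langle s,t\rangle$, then
$$w_0\Sigma\subset H_+(s)\cap H_+(t)\cap tH_+(s).$$
Since $Y$ is nowhere dense, $w_0\D\Sigma$ contains a point outside $Y$. This point lies in the required intersection.
\end{proof}

\begin{theorem}\label{nec}
A hyperbolic Coxeter group with connected boundary and finite labels satisfies \eqref{D} if and only if its boundary has the CLP.
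\end{theorem}

\begin{proof}
One direction is Theorem \ref{suff}. Conversely, the CLP gives $Q>1$ by Theorem \ref{critical}(4). Every parabolic limit set is a translate of some $\D\Ga_I$, so \eqref{D} follows from Lemma \ref{connected} and Proposition \ref{nonsep}.
\end{proof}

\subsection{Thin sets}

Call a compact set $E\subset Z$ \emph{thin} if there is $\delta\in(0,1)$ such that every non-constant curve $\ga$ has a point at distance at least $\delta\diam\ga$ from $E$. Then $\ga$ has a subcurve of diameter at least $\frac\delta4\diam\ga$ which stays at distance at least $\frac\delta2\diam\ga$ from $E$. It follows that a finite union of thin sets is thin.

The limit set $E$ of a virtually free parabolic subgroup is thin. Indeed it is quasisymmetric to the boundary of a tree, hence uniformly disconnected \cite{He}. A curve $\ga\subset N_{\delta\diam\ga}(E)$ would give a chain in $E$ with steps at most $3\delta\diam\ga$ and with ends at distance at least $(1-2\delta)\diam\ga$. This is impossible for small $\delta$.

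\begin{proposition}\label{thin}
Let $\nu$ control $\F_t(Z)$, and let $Y\subset Z$ be closed. Suppose that $\nu$-almost every point of $Y$ lies in a given countable union of thin sets. Then $\Mod_Q(\F_t(Y),G_k)\to0$.
\end{proposition}

\begin{proof}
Let $\eps>0$. Choose a thin set $E$, with constant $\delta$, such that $\nu(Y\setminus E)<\eps$. Let $j$ be large, $r=2^{-j}$ and $k\ge j$. For $B\in G_j$, Lemma \ref{rescale} and \eqref{bounded} provide two functions on $G_k$:
\begin{itemize}
\item $\psi_B$, admissible for $\F_{r/2}(2B)$, of mass bounded independently of $j$, $k$ and $E$;
\item $\psi'_B$, admissible for $\F_{\delta r/8}(2B\setminus N_{\delta r/4}(E))$, of mass bounded in terms of $\delta$.
\end{itemize}
A curve of $\F_t(Y)$ which meets $B$ has a subcurve in each of these two families. Summing over the balls $B\in G_j$ which meet $Y$, define
$$\rho_j=\sum_B\nu(\Lambda B\setminus E)^{1/Q}\psi_B,\qquad\rho'_j=\sum_B\nu(\Lambda B\cap E)^{1/Q}\psi'_B .$$
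Since $\nu$ controls $\F_t(Z)$, the function $\rho_j+\rho_j'$ is admissible for $\F_t(Y)$. By \eqref{overlap}, for $j$ large,
$$\|\rho_j\|_Q^Q\le C_1\,\nu\big(N_{(\Lambda+1)r}(Y)\setminus E\big)\le C_1\eps,\qquad\|\rho_j'\|_Q^Q\le C_2,$$
where $C_1$ does not depend on $E$, and $C_2$ does not depend on $j$ or $k$.

The function $\rho_j'$ is supported on balls meeting the layer $N_{(\Lambda+2)r}(E)\setminus N_{\delta r/4}(E)$. Choose $N$ large values of $j$ whose layers are at positive distance from one another. For $k$ large the corresponding $\rho'_j$ have disjoint supports. The average of the $N$ functions $\rho_j+\rho'_j$ is admissible, and its norm is at most
$$(C_1\eps)^{1/Q}+C_2^{1/Q}N^{1/Q-1}.$$
As $Q>1$ and $N$ is arbitrary, $\limsup_k\Mod_Q(\F_t(Y),G_k)\le C_1\eps$.
\end{proof}

\section{Symmetry and attainment}\label{secatt}

This section shows how a compact group of symmetries can prevent the conformal dimension from being attained. Recall that $F\subset Z$ is \emph{porous} if there is $c>0$ such that every ball of radius $r\le\diam Z$ contains a ball of radius $cr$ disjoint from $F$. By the Lebesgue density theorem, a closed porous set is null for every doubling measure.

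\begin{proposition}\label{obstruction}
Suppose $Z$ has the CLP, and let $K$ be a compact group acting continuously on $Z$ by isometries. Let $\{D_i\}$ be a family of disjoint open sets, and let $F=Z\setminus\bigcup_iD_i$. Assume that:
\begin{enumerate}
\item the frontier of each $D_i$ is contained in a single $K$-orbit;
\item $F$ is porous;
\item $F$ meets at least two $K$-orbits.
\end{enumerate}
Then no Ahlfors $Q$-regular metric on $Z$ is quasi-Moebius equivalent to $d$.
\end{proposition}

\begin{proof}
Let $d'$ be such a metric, and let $\mu$ be its $Q$-dimensional Hausdorff measure. Balls and neighborhoods will refer to $d$. Since $Z$ is bounded, $d'$ is quasisymmetric to $d$. Hence $\mu$ is doubling for $d$, and for each $\lambda\geq1$
\begin{equation}\label{regular}
\big(\diam_{d'}\lambda B\big)^Q\le C_\lambda\,\mu(B)\qquad\text{for every ball }B.
\end{equation}

Pick $z_0,z_1\in F$ in distinct orbits, and a $d'$-Lipschitz function $f_0$ equal to $0$ on $Kz_0$ and to $1$ on $Kz_1$. Let
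$$f(z)=\int_Kf_0(\kappa z)\,d\kappa ,$$
where $d\kappa$ is the Haar probability measure. The function $f$ is continuous and $K$-invariant, so it is constant on the frontier of each $D_i$. These frontiers are non-empty and contained in $F$. Define $\bar f$ to be $f$ on $F$, and on $D_i$ to be the value of $f$ on the frontier of $D_i$.

Choose $\lambda\geq1$ such that any two points of a ball $B$ are joined by a curve in $\lambda B$. If $\lambda B$ does not meet $F$, then $B$ lies in one $D_i$ and $\bar f$ is constant on $B$. If $\lambda B$ meets $F$, then every point of $B\cap D_i$ is joined to $F$ by a curve in $\lambda^2B$, and this curve meets the frontier of $D_i$. In that case $\bar f(B)\subset f(\lambda^2B)$. Thus, writing $\osc$ for the oscillation,
$$\osc(\bar f,B)\le\begin{cases}\osc(f,\lambda^2B)&\text{if }\lambda B\cap F\ne\emptyset,\\0&\text{otherwise.}\end{cases}$$
In particular $\bar f$ is continuous. Since $\bar f(z_0)=0$ and $\bar f(z_1)=1$, there are non-degenerate continua $E_0,E_1$ with $\bar f\le\frac14$ on $E_0$ and $\bar f\ge\frac34$ on $E_1$.

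The function $B\mapsto2\osc(\bar f,B)$ on $G_k$ is admissible for $\F(E_0,E_1)$. In the following sums, $B$ runs over the balls of $G_k$ with $\lambda B\cap F\ne\emptyset$. Jensen's inequality, \eqref{regular} and the bounded overlap of $G_k$ give
\begin{align*}
\Mod_Q(\F(E_0,E_1),G_k)&\lesssim\int_K\sum_B\osc\big(f_0,\kappa(\lambda^2B)\big)^Qd\kappa\lesssim\int_K\sum_B\mu(\kappa B)\,d\kappa\\
&\lesssim\int_K\mu\big(N_{(\lambda+1)2^{-k}}(\kappa F)\big)\,d\kappa .
\end{align*}
Each $\kappa F$ is closed and porous, hence $\mu$-null. By dominated convergence the last integral tends to $0$. This contradicts the lower bound in the CLP.
\end{proof}

\section{Examples}\label{secex}

We now apply the preceding results to two families of groups.

\subsection{Products of two simplices}

The Davis chamber is a product of two simplices of dimension at least $2$ when $S=T_1\sqcup T_2$ with $|T_i|\ge3$, and $\Ga_I$ is finite exactly when $I$ contains neither $T_1$ nor $T_2$.

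\begin{proposition}\label{product}
Every hyperbolic Coxeter group of this form satisfies \eqref{D}. Hence its boundary has the CLP.
\end{proposition}

\begin{proof}
Let $n=|S|-2\geq 4$. The nerve is the join of the boundaries of two simplices, so it is an $(n-1)$-sphere and the Davis complex is an $n$-manifold. By \cite{BeM}, $\D\Ga$ is connected and has topological dimension $n-1$. Thus $Q\ge n-1$.

Let $I=S\setminus\{s\}$, say with $s\in T_2$. The cosine form on $\hr^I$ is positive definite on the hyperplane obtained by omitting an element of $T_1$. It is indefinite on $\hr^{T_1}$, since $\Ga_{T_1}$ is a minimal infinite special subgroup and is not affine, $\Ga$ being hyperbolic. So it has signature $(n,1)$, and $\Ga_I$ acts on $\hh^n$ as a discrete reflection group whose fundamental polyhedron has $n+1$ faces \cite{V}. This action is geometrically finite. It has no cusps because $\Ga_I$ has no affine special subgroup, so it is convex cocompact (see \cite{DH}). It is not cocompact: otherwise the polyhedron would be a compact simplex, and the proper special subgroup $\Ga_{T_1}$ would be finite.

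It follows that every proper special subgroup of $\Ga$ acts on $\hh^n$ convex cocompactly but not cocompactly. If its boundary is connected, its limit set in $\D\hh^n$ is Ahlfors regular of dimension less than $n-1$ \cite{Su,Tu}, and is quasi-Moebius homeomorphic to that boundary. This proves \eqref{D}.
\end{proof}

\subsection{Highly symmetric groups}\label{symmetric}

Let $L$ be a finite connected graph without triangles, with vertex set $S$ and all valences at least $3$. For $v\in S$, let $N(v)$ be the set of neighbors of $v$, let $\st(v)=N(v)\cup\{v\}$, and let $\Aut_v$ be the group of automorphisms of $L$ fixing $\st(v)$ pointwise. We assume that $L$ is \emph{highly symmetric}: whenever $v$ and $w$ are adjacent, $\Aut_v$ is transitive on $N(w)\setminus\{v\}$. Let $q\ge4$ be even, and let $\Ga$ be the Coxeter group with label $q$ on the edges of $L$ and $\infty$ elsewhere.

\begin{theorem}[{\cite[Section 9.3 and Proposition 9.2]{BK1}}]\label{BKsym}
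The group $\Ga$ is hyperbolic, and its boundary $Z$ is a Menger curve with the CLP.
\end{theorem}

The Davis complex is obtained from $X$ by filling each coset of $\langle v,u\rangle$, for $v,u$ adjacent, with a $2q$-gon. In it, a wall is a tree which crosses polygons from one edge to the opposite one. Opposite edges have the same type because $q$ is even. So all edges of $gW_v$ have type $v$, and the polygons crossed by $gW_v$ have their vertices in $g\Ga_{\st(v)}$.

We identify geodesic rays from $e$ with infinite reduced words in $S$. For $u\in N(v)$, let $c^v_u=uvu\cdots u$ be the alternating word with $q-1$ letters. It joins the edge $(e,v)$ to the opposite edge of the polygon of type $\{u,v\}$. Following the branches of the tree, we see that $\D W_v$ is the set of endpoints of the words
\begin{equation}\label{wall}
c^v_{u_1}c^v_{u_2}c^v_{u_3}\cdots,\qquad u_i\in N(v),\quad u_{i+1}\ne u_i .
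\end{equation}
These words are reduced by Tits' solution of the word problem. Indeed they have no repeated consecutive letter, and no braid relation applies, since $u_i$ and $u_{i+1}$ are not adjacent.

\subsection*{Twists}
The following construction is due to Haglund; see the proof of \cite[Lemma 9.3]{BK1}. An element $\phi\in\Aut_v$ induces an automorphism of $X$ which preserves $H_\pm(v)$ and fixes $\Ga_{\st(v)}$ pointwise. In particular it fixes every edge of $W_v$. So there is an automorphism $\tau$ of $X$ equal to the identity on $H_-(v)$ and to $\phi$ on $H_+(v)$. If $|gv|>|g|$, we call $g\tau g^{-1}$ a \emph{twist}. It fixes $e$. If $\pi$ is a reduced word for $gv$ ending in $v$, the twist acts on the reduced words beginning with $\pi$ by
\begin{equation}\label{twist}
\pi\,s_1s_2s_3\cdots\ \longmapsto\ \pi\,\phi(s_1)\phi(s_2)\phi(s_3)\cdots .
\end{equation}

Let $K$ be the closure of the group generated by all twists, in the compact group of automorphisms of $X$ fixing $e$. It acts continuously on $Z$ by isometries. A neighbor of $e$ which lies in $gH_+(v)$ is an endpoint of an edge of $gW_v$, so twists fix all neighbors of $e$. The half-space $H_+(s)$ consists of the vertices closer to $s$ than to $e$. Therefore
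\begin{equation}\label{preserve}
K\text{ preserves }\D H_+(s)\text{ for every }s\in S.
\end{equation}

For an infinite reduced word $\xi$, let $J(\xi)\subset S$ be the set of letters which occur infinitely often.

\begin{lemma}\label{recurrent}
Let $\mathbb P$ be a $K$-invariant probability measure on the space of infinite reduced words. For $\mathbb P$-almost every $\xi$, either $J(\xi)=S$ or $J(\xi)$ spans a forest in $L$.
\end{lemma}

\begin{proof}
Let $\Omega_J=\{\xi~;~J(\xi)=J\}$, and suppose $\mathbb P(\Omega_J)>0$. Let $v\in J$ and $\phi\in\Aut_v$. For a finite reduced word $\pi$, let $[\pi]$ be the set of infinite reduced words which begin with it. If $\pi$ ends in $v$, the twist \eqref{twist} maps $[\pi]\cap\Omega_J$ onto $[\pi]\cap\Omega_{\phi J}$, so these sets have equal measure. Every word in $\Omega_J\cup\Omega_{\phi J}$ contains $v$ infinitely often. Decomposing an arbitrary cylinder according to the next occurrence of $v$, we see that the restrictions of $\mathbb P$ to $\Omega_J$ and to $\Omega_{\phi J}$ agree on all cylinders. They are therefore equal, and so $\phi J=J$.

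Let $L_0$ be the union of all cycles of $L$ with vertices in $J$, and suppose that it is non-empty. It is invariant under $\Aut_v$ for every $v\in J$. A vertex $w$ of $L_0$ lies on two edges $wv$ and $wv'$ of $L_0$. Applying $\Aut_v$ to $wv'$ shows that all edges of $L$ at $w$ belong to $L_0$. As $L$ is connected, $L_0=L$ and $J=S$.
\end{proof}

\begin{proposition}\label{symD}
The group $\Ga$ satisfies \eqref{D}.
\end{proposition}

\begin{proof}
By Theorems \ref{BKsym} and \ref{critical}(4) we have $Q>1$. Let $Y=\D\Ga_I$ be connected, with $I\ne S$. Let $E$ be the union of the sets $g\,\D\Ga_J$, where $g\in\Ga$ and $J$ spans a forest. These groups $\Ga_J$ are virtually free, so $E$ is a countable union of thin sets.

If a word $\xi$ has its endpoint in $Y$, then $J(\xi)\subset I$. Indeed the ray stays within some distance $R$ of $\Ga_I$. Each wall of type outside $I$ which it crosses separates the rest of the ray from $\Ga_I$, so there are at most $R$ such walls. If moreover $J(\xi)$ spans a forest, the endpoint lies in $E$.

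Let $z\in Z$ be the endpoint of a word $\xi$. Apply Lemma \ref{recurrent} to the image of the Haar measure under $\kappa\mapsto\kappa\xi$. It shows that $\kappa z\notin Y\setminus E$ for almost every $\kappa\in K$. By Fubini's theorem, $\nu(Y\setminus E)=0$ for every finite $K$-invariant measure $\nu$ on $Z$. Lemma \ref{measure} and Proposition \ref{thin} now give $\Mod_Q(\F_t(Y),G_k)\to0$ for every $t>0$. Hence $\Confdim(Y)<Q$ by Theorem \ref{critical}(3).
\end{proof}

\subsection{Boundaries which are not Loewner}\label{nonatt}

We keep the assumptions of Subsection \ref{symmetric}.

\begin{proposition}\label{dead}
Suppose there are $v,w\in S$ such that $\st(v)\cap\st(w)=\emptyset$, and such that the stabilizer of $w$ in $\Aut_v$ is transitive on $N(w)$. Then $Z$ does not attain its Ahlfors regular conformal dimension.
\end{proposition}

\begin{proof}
We verify the hypotheses of Proposition \ref{obstruction}. Let
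$$R=\{g\in\Ga~;~|gv|<|g|\}.$$
For any $g\in \Ga$, the generators $s$ with $|gs|<|g|$ generate a finite group \cite[Lemma 4.7.2]{D}. If $g\in R$, they therefore belong to $\st(v)$, and none belongs to $\st(w)$. So $g$ is the unique shortest element of $g\Ga_{\st(w)}$, and
\begin{equation}\label{additive}
|gh|=|g|+|h|\qquad\text{for }g\in R,\ h\in\Ga_{\st(w)}.
\end{equation}
In particular $e\in gH_-(w)$. For $g\in R$ consider the open set
$$D_g=Z\setminus g\,\D H_-(w)\subset g\,\D H_+(w).$$
Its frontier is contained in $g\,\D W_w$.

\emph{First step: the sets $D_g$ are nested or disjoint.} Let $g,g'\in R$. If the walls $gW_w$ and $g'W_w$ meet in the Davis complex, they cross a common polygon. Then $g\Ga_{\st(w)}=g'\Ga_{\st(w)}$, and so $g=g'$. Thus distinct elements of $R$ give disjoint walls. Since neither $gH_+(w)$ nor $g'H_+(w)$ contains $e$, these half-spaces are nested or disjoint. Correspondingly, $D_g$ and $D_{g'}$ are nested or disjoint. Only finitely many walls separate $e$ from a given vertex, so each of these half-spaces lies in a maximal one. The sets $D_g$ attached to the maximal half-spaces form a disjoint family, and the complement of their union is
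$$F=Z\setminus\bigcup_{g\in R}D_g .$$

\emph{Second step: for $g\in R$, the set $g\,\D W_w$ lies in one $K$-orbit.} Choose a reduced word $\pi$ for $g$ ending in $v$. By \eqref{wall} and \eqref{additive}, the points of $g\,\D W_w$ are the endpoints of the reduced words
$$\pi\,c^w_{u_1}c^w_{u_2}\cdots,\qquad u_i\in N(w),\quad u_{i+1}\ne u_i .$$
Twist at the last letter of $\pi$ by an element of $\Aut_v$ fixing $w$. The result is a word of the same form, and by hypothesis $u_1$ can be changed to any element of $N(w)$. Next, the last letter of $c^w_{u_i}$ is $u_i$, and $\Aut_{u_i}$ fixes $w$. Twisting at this letter again gives a word of the same form, and leaves $u_1,\dots,u_i$ unchanged. As $L$ is highly symmetric, $u_{i+1}$ can be changed to any element of $N(w)\setminus\{u_i\}$. So $K$ can make any one of these words agree with any other on an arbitrarily long prefix. The orbits of $K$ are closed, and the assertion follows.

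\emph{Third step: $F$ is porous.} Let $\zeta$ be the endpoint of $wvwv\cdots$. It lies in $\D H_+(w)$, and it is not fixed by $w$, which exchanges the two ends of the infinite dihedral group $\langle v,w\rangle$. So $\dist(\zeta,\D H_-(w))>0$.

Let $z\in Z$, and let $h$ be the $n$-th vertex of a ray from $e$ to $z$. One of $h$ and $hv$ belongs to $R$; call it $g$. By \eqref{additive}, $|gw|>|g|$. As $v$ and $w$ generate an infinite group, they cannot both shorten the same element, so $|gwv|>|gw|$, and so on. Hence there is a geodesic ray from $e$ to $g\zeta$ through $g$, and $d(z,g\zeta)\lesssim a^{-n}$. On the other hand $d(gx,gy)\gtrsim a^{-|g|}d(x,y)$ for all $x,y\in Z$, so
$$\dist\big(g\zeta,\,g\,\D H_-(w)\big)\gtrsim a^{-n}.$$
Thus $D_g$ contains a ball of radius $\asymp a^{-n}$ at distance $\lesssim a^{-n}$ from $z$. The constants do not depend on $z$ or $n$, so $F$ is porous.

\emph{Last step: $F$ meets two orbits.} Let $s,s'$ be distinct neighbors of $w$. They are not adjacent. Let $z_0$ and $z_1$ be the endpoints of $s'ss's\cdots$ and $ss'ss'\cdots$. These rays cross no wall of type $w$, so they remain in $gH_-(w)$ for every $g\in R$. Hence $z_0,z_1\in F$. The reflection $s$ exchanges $z_0$ and $z_1$, so neither lies in $\D W_s$. Therefore $z_1\in\D H_+(s)$ and $z_0\notin\D H_+(s)$. By \eqref{preserve} they lie in distinct orbits.
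\end{proof}

\begin{theorem}\label{counter}
Let $n\ge6$ and let $q\ge4$ be even. The group $\Ga_{n,q}$ is hyperbolic and satisfies \eqref{D}. Its boundary has the CLP, does not attain its Ahlfors regular conformal dimension, and is not quasi-Moebius homeomorphic to a Loewner space.
\end{theorem}

\begin{proof}
The graph $L_n$ is connected and bipartite, with valences $n-2$ and $3$. We check that it is highly symmetric. Let $P$ be a pair contained in a triple $T$. The group $\Sym(P)$ lies in $\Aut_P$ and exchanges the two other pairs contained in $T$. The group $\Sym(\{1,\dots,n\}\setminus T)$ lies in $\Aut_T$ and is transitive on the other triples containing $P$. So Theorem \ref{BKsym} and Proposition \ref{symD} apply.

Now take $v=\{1,2,3\}$ and $w=\{4,5,6\}$. Their stars are disjoint. The group $\Sym(w)$ lies in $\Aut_v$, fixes $w$, and is transitive on the three pairs contained in $w$. By Proposition \ref{dead} the conformal dimension is not attained.

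Finally, if the boundary were quasi-Moebius homeomorphic to a $p$-Loewner space, it would have the CLP with exponent $p$. Then $p=Q$ by Theorem \ref{critical}(4), and the conformal dimension would be attained.
\end{proof}

\subsection*{Remarks and questions}

1) The upper bound for polygonal complexes in \cite{BK2} gives
$$1<\Confdim(\D\Ga_{n,q})\le1+\frac{\log(n-3)}{\log(2q-3)}.$$
So the groups $\Ga_{6,q}$ fall into infinitely many quasi-isometry classes. Their torsion-free subgroups of finite index are also counterexamples.

\medskip

2) Does the CLP imply \eqref{D} for every hyperbolic Coxeter group? Theorem \ref{nec} and Proposition \ref{symD} cover finite labels and the groups of Subsection \ref{symmetric}. By Proposition \ref{nonsep}, a connected parabolic limit set violating \eqref{D} in a boundary with the CLP would have to separate that boundary.

\medskip

3) Our obstruction uses an infinite compact group of symmetries. It leaves open whether the boundaries in Proposition \ref{product} are Loewner, and whether Kleiner's conjecture holds for groups with Sierpinski carpet boundary.

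\end{document}
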